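# Holt's conjectures on the cohomology of locally finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a locally finite group of cardinality $\aleph_n$, and let $A$ be an abelian group. We prove in ZFC that $H^*(G,\mathbb ZG\otimes A)$ is concentrated in degree $n+1$, where it contains a copy of $A^{\aleph_n}$. In particular $\operatorname{cd}_{\mathbb Q}G=n+1$. This proves conjectures made by Holt in 1981. We also extend the lower bound on cohomological dimension to all amenable groups, and determine which abelian groups lie in Kropholler's class $\mathbf H\mathfrak F$.

## 1. Introduction

For a group $G$ and an abelian group $A$, let $AG=\mathbb ZG\otimes_{\mathbb Z}A$ be the induced module. The letter $n$ denotes a natural number, and all results are proved in ZFC.

**Theorem A.** *Let $G$ be a locally finite group and $A$ an abelian group.*

1. *If $|G|\ge\aleph_n$, then $H^i(G,AG)=0$ for $0\le i\le n$.*
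2. *If $|G|=\aleph_n$, then $H^{n+1}(G,AG)$ contains a subgroup isomorphic to $A^{\aleph_n}$, and has cardinality $|A|^{\aleph_n}$.*

Vanishing above degree $n+1$ is the case $M=AG$ of the following theorem of Dicks, Kropholler, Leary and Thomas [2, Theorem 3.10].

**(UB)** *Let $G$ be locally finite with $|G|\le\aleph_n$. Let $M$ be a $\mathbb ZG$-module with $H^i(F,M)=0$ for all $i>0$ and all finite $F\le G$. Then $H^i(G,M)=0$ for $i>n+1$.*

Theorem A therefore proves Holt's conjecture [5], in the form stated in [2, Conjecture 1.2], together with its refinement [2, Conjecture 1.6]. It also proves Holt's dimension conjecture ([3]; [2, Conjecture 1.7]).

**Corollary B.** *Let $G$ be locally finite, and let $R$ be a nonzero ring in which the orders of the elements of $G$ are invertible. If $|G|=\aleph_n$, then $\operatorname{cd}_RG=n+1$, and the least dimension of a model for $\underline EG$ is $n+1$. If $|G|\ge\aleph_\omega$, both dimensions are infinite.*

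*Proof.* Let $|G|=\aleph_n$. Theorem A(2) gives $H^{n+1}(G,RG)\ne0$, and (UB) gives $\operatorname{cd}_RG\le n+1$. There is an $(n+1)$-dimensional $\underline EG$ [2, Theorem 2.6], and $H^i(G,RG)$ vanishes above the dimension of any $\underline EG$ [2, Corollary 3.9]. The last assertion follows by passing to subgroups. ∎

### Previous results

To my knowledge, the best earlier results are the following; see [2, §1].

- Holt [5] proved Theorem A(1) for $i\le1$: uncountable locally finite groups have one end.
- Holt [4] proved Theorem A(1) when every proper subgroup of $G$ has finite index in a strictly larger subgroup.
- Theorem A(2) was known for $n\le1$ [2, Theorems 4.5 and 5.4].
- Kropholler and Thomas [7] proved that the dimension conjecture is *consistent* with ZFC. Their method also gives the consistency of the cardinality formula when $|A|\le\aleph_n$ [2, 1.5(5)].
- For general $n$, the dimension conjecture was known in ZFC for special classes of groups, including abelian groups, by work of Chen, Osofsky and Holt.

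Theorem A removes all restrictions on the group, the degree, the coefficients and the set theory. In Section 6 we prove two complements.

**Theorem C.**

1. *If $G$ is amenable and $|G|\ge\aleph_n$, then $\operatorname{cd}_RG\ge n+1$ for every nonzero ring $R$.*
2. *An abelian group belongs to $\mathbf H\mathfrak F$ if and only if its cardinality is at most $\aleph_\omega$. In particular, $\mathbf H\mathfrak F\ne\mathbf{LH}\mathfrak F$.*

By (1), an amenable group of finite cohomological dimension has cardinality less than $\aleph_\omega$. For elementary amenable groups this is one assertion of a conjecture of Bridson and Kropholler [1, Conjecture III.1]; their exact formula is not proved here. Part (2) proves [2, Conjecture 7.12]. For the hierarchy $\mathbf H\mathfrak F$, see [2, §7] and [6].

### Method

The main work is Theorem A(1), whose proof has three ingredients.

1. A counting lemma shows that a module of small rank cannot map nontrivially to elements of small support. It is a variant of the familiar uncertainty principle for finite groups, in which finitely many cosets may be deleted.
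2. A cocycle factors through a complex whose homology has both small rank and small support. This homology can be used in either variable of Ext, so vanishing ranges can be added.
3. Counting requires comparing $|F\cap W|$ with $|F\cap H|$ for finite subgroups $F$, and the cardinalities of $W$ and $H$ need not control this. We order subgroups by their growth along an ultrafilter, and let the cofinality of that order determine the induction.

Lemma 4.3 is Robinson's gluing argument; see [2, Lemma 6.2]. The use of stationary sets in Section 5 follows [2, Theorem 5.4]. The descents from $\aleph_n$ to $\aleph_{n-1}$ in Sections 5 and 6 are in the tradition of Osofsky's and Mitchell's lower bounds for projective dimension.

## 2. Thin presheaves and a counting lemma

In Sections 2–4 we fix a locally finite group $\Gamma$, and $G$ denotes a subgroup of $\Gamma$. For a finitely generated abelian group $X$, let $d(X)$ be its least number of generators. This number does not increase on passing to subgroups or quotients.

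### Modules with supports

Let $\mathcal B$ be the ring of functions $\Gamma\to\mathbb Z$ with finite image, and let $1_S$ be the characteristic function of $S\subseteq\Gamma$. Put
$$\Lambda_G=\mathcal B\rtimes G,\qquad g\,1_S=1_{gS}\,g .$$

An element $v$ of a $\Lambda_G$-module is *supported on* $S$ if $1_Sv=v$. For $l\ge0$, a module has *type $l$* if each element is supported on a set of cardinality at most $\aleph_l$. It has *type $-1$* if each element is supported on a finite set. Types pass to subquotients, and are preserved by restriction to subgroups of $G$. The module $A\Gamma$ has type $-1$.

### Presheaves

Call $D\subseteq\Gamma$ *open* if its complement is a finite union of left cosets of subgroups of $\Gamma$. The subgroups are arbitrary and may differ from one another. Open sets are closed under finite intersections and left translations, and $\Gamma$ is open.

A *$G$-presheaf* $N$ consists of abelian groups $N(D)$ for open $D$, transitive restriction maps $u\mapsto u|_{D'}$ for $D'\subseteq D$, and a compatible action $g:N(D)\to N(gD)$ of $G$. There is no sheaf condition. These objects form an abelian category in which exactness is tested at each $D$.

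Let $N^\sharp$ be the $\mathcal B$-module generated by symbols $[u]$, additive in $u\in N(D)$, subject to
$$[u|_{D'}]=1_{D'}[u]\qquad(D'\subseteq D).$$
It is naturally a $\Lambda_G$-module.

*The functor $N\mapsto N^\sharp$ is exact.* Indeed, $\mathcal B$ is the ring of locally constant integer-valued functions on the Stone space of ultrafilters on $\Gamma$, so exactness of $\mathcal B$-modules can be tested on stalks. The stalk of $N^\sharp$ at an ultrafilter $p$ is the directed colimit of the groups $N(D)$ over the open sets $D\in p$.

A *free* $G$-presheaf $C$ is specified by a free $G$-set $G\times I$ of basis elements and open sets $D(e)$ with $D(ge)=gD(e)$. We identify $I$ with $\{1\}\times I$. The group $C(D)$ is free abelian on those $e$ with $D\subseteq D(e)$. Every $G$-presheaf has a free resolution. Moreover,
$$C^\sharp=\bigoplus_{e\in G\times I}\mathcal B1_{D(e)}e,\qquad 
\operatorname{Hom}_{\Lambda_G}(C^\sharp,M)=\prod_{e\in I}1_{D(e)}M .$$
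Thus $\sharp$ takes free resolutions to projective resolutions.

The constant presheaf $\mathbb Z$ has $\mathbb Z^\sharp=\mathcal B$. An ordinary free $\mathbb ZG$-resolution of $\mathbb Z$, with all $D(e)=\Gamma$, shows that
$$\operatorname{Ext}^*_{\Lambda_G}(\mathbb Z^\sharp,M)=H^*(G,M).\tag{2.1}$$

### Thinness

Let $E\le G$. An element $u\in N(D)$ is *$E$-thin* if there are a finite set $Y\subseteq G$ and a constant $\nu$ such that
$$d\big\langle (tu)|_{D'}: t\in F,\ D'\subseteq tD\big\rangle\le\nu\,[F:F\cap E]\tag{2.2}$$
for every finite subgroup $F\le G$ containing $Y$ and every open $D'$. We say that $Y$ *witnesses* thinness. The presheaf $N$ is $E$-thin if all its elements are.

Sums, translates and restrictions of thin elements are thin. Subquotients of thin presheaves are thin. If $W\le E$, then $E$-thin implies $W$-thin. The constant presheaf $\mathbb Z$ is $G$-thin.

For $W,H\le G$, say that *$W$ outweighs $H$ in $G$* if, for every finite $Y\subseteq G$ and every constant $\nu$, there is a finite subgroup $F\le G$ with
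$$Y\subseteq F,\qquad |F\cap W|>\nu\,|F\cap H|.$$
This property persists if $W$ is enlarged or $H$ is made smaller. It also passes to any subgroup $G'\le G$ containing $W$ and $H$, on replacing $F$ by $F\cap G'$. An infinite subgroup outweighs every finite subgroup.

**Lemma 2.1.** *Let $N$ be a $W$-thin $G$-presheaf, let $\varphi:N^\sharp\to M$ be $\Lambda_G$-linear, and let $u\in N(D)$. Suppose that $\varphi[u]$ is supported on $S$, and that $W$ outweighs in $G$ a subgroup $H$ containing $G\cap SS^{-1}$. Then $\varphi[u]=0$.*

*Proof.* Suppose that $v=\varphi[u]\ne0$. Write $\Gamma\setminus D=y_1L_1\cup\dots\cup y_rL_r$. Take $Y$ and $\nu$ as in (2.2), and a finite subgroup $F\le G$ containing $Y$ with
$$|F\cap W|>4^r\nu\,|F\cap H|.\tag{2.3}$$

The sets $tS$ and $tD$, for $t\in F$, generate a finite Boolean algebra whose atoms are permuted by $F$. Since $v$ is supported on $S\cap D$, some atom $B\subseteq S\cap D$ has $w=1_Bv\ne0$. Fix $x\in B$.

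For each $k\le r$, colour the left cosets of $L_k$ red or blue, making all choices independently and uniformly at random. Let $T_0$ consist of those $t\in F$ such that, for every $k$, the coset $txL_k$ is red and the coset $ty_kL_k$ is blue in the $k$th colouring. Since $xL_k\ne y_kL_k$, each $t$ lies in $T_0$ with probability $4^{-r}$. Fix colourings with $|T_0|\ge4^{-r}|F|$.

For $s,t\in T_0$ and every $k$ we have $sxL_k\ne ty_kL_k$. Hence $sx\in tD$, and so $sB\subseteq tD$.

Choose $T\subseteq T_0$ containing one element from each left coset of $F\cap H$ that meets $T_0$. Then
$$|T|\ge4^{-r}[F:F\cap H].$$
If $s,t\in T$ and $sx\in tS$, then $t^{-1}s\in G\cap Sx^{-1}\subseteq H$, so $s=t$. Thus $sB\cap tS=\varnothing$ for distinct $s,t\in T$.

Put $D'=\bigcap_{t\in T}tD$. For $s,t\in T$ we obtain
$$1_{sB}\,\varphi[(tu)|_{D'}]=1_{sB}\,tv=\begin{cases}sw&\text{if }s=t,\\0&\text{if }s\ne t.\end{cases}$$
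So the group generated by the elements $(tu)|_{D'}$, $t\in T$, maps onto a direct sum of $|T|$ copies of the nonzero cyclic group $\mathbb Zw$. By thinness, $|T|\le\nu[F:F\cap W]$. This contradicts (2.3). ∎

## 3. Localising a cocycle

Throughout this section, $C$ is a free resolution of an $E$-thin $G$-presheaf $N$, with graded basis $G\times I$.

**Lemma 3.1.** *There is a family of pairs $(L,J)$, with $L\le G$ and $J\subseteq I$, called* closed *pairs, with the following properties.*

1. *Intersections of closed pairs, and unions of chains of closed pairs, are closed. If $\kappa$ is infinite, each subset of $G\sqcup I$ of size at most $\kappa$ lies in a least closed pair, which has size at most $\kappa$.*
2. *If $(L,J)$ is closed, then $L\times J$ spans a complex $C_{L,J}$ of free $L$-presheaves, which is a resolution of an $(E\cap L)$-thin $L$-presheaf $N_{L,J}$.*

*Proof.* For a finite set $\Phi$ of basis elements put $D_\Phi=\bigcap_{e\in\Phi}D(e)$, so that $\mathbb Z\Phi\subseteq C(D_\Phi)$. Associate to $\Phi$ the following countably many objects:

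- the chains $\partial e$, for $e\in\Phi$;
- for each $z\in\mathbb Z\Phi$ that is a boundary in $C(D_\Phi)$, a chosen chain in $C(D_\Phi)$ with boundary $z$;
- for each $z\in\mathbb Z\Phi$ of degree $0$, a chosen witness $Y$ to the thinness of its class in $N(D_\Phi)$.

Call $(L,J)$ closed if, whenever $\Phi\subseteq L\times J$, the associated chains involve only $L\times J$ and the associated witnesses lie in $L$. Property (1) is immediate.

Let $(L,J)$ be closed, and let $\Phi\subseteq L\times J$ be finite. Then
$$C_{L,J}(D_\Phi)\to C(D_\Phi)\quad\text{is injective on homology},\tag{3.1}$$
because adjoining to $\Phi$ the basis elements of a chain in $C_{L,J}(D_\Phi)$ does not change $D_\Phi$. Any cycle in $C_{L,J}(D)$ is the restriction of a cycle over $D_\Phi$, where $\Phi$ is the set of basis elements occurring in it. So $C_{L,J}$ is exact in positive degrees.

For thinness it suffices to consider the class $u\in N_{L,J}(D_\Phi)$ of some $z\in\mathbb Z\Phi$. Let $F\le L$ be a finite subgroup containing the chosen witness. Given $D'$, put
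$$T=\{t\in F:D'\subseteq tD_\Phi\},\qquad D''=D_{T\Phi}.$$
By (3.1), the elements $(tu)|_{D''}$, $t\in T$, generate a group satisfying the bound (2.2). Restriction to $D'$ preserves this bound. ∎

**Lemma 3.2.** *Let $k\ge0$, let $W\le E$ have cardinality at most $\aleph_k$, and let $M$ be a $\Lambda_G$-module of type $k$. Let $c\in\operatorname{Hom}_{\Lambda_G}(C_i^\sharp,M)$ be a cocycle.*

*There is a subcomplex $U\subseteq C$, free on the same basis but with open sets $D(e)\setminus K(e)$, where $|K(e)|\le\aleph_k$, such that $Q=C/U$ has the following properties.*

1. *The cocycle $c$ factors through $Q^\sharp$.*
2. *The terms of $Q^\sharp$ have type $k$.*
3. *Every homology presheaf $H_q(Q)$ is $W$-thin.*

*Proof.* For $f\in I$, choose a set $S_f\subseteq\Gamma$ of size at most $\aleph_k$ supporting $c(f)$; take $S_f=\varnothing$ in degrees other than $i$. Let $(L_f,J_f)$ be the least closed pair containing $W$ and $f$. Let $K_f\le\Gamma$ be generated by $L_f$ and the sets $S_{f'}$ with $f'\in J_f$. Define $K(gf)=gK_f$.

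Consider the $G$-set $X=\bigsqcup_{f\in I}G/L_f$. For $\xi=gL_f$ in the summand indexed by $f$, put
$$\Sigma_\xi=gL_f\times J_f,\qquad K_\xi=gK_f .$$
If $f'\in J_f$, then $K_{f'}\le K_f$. Consequently $e\in\Sigma_\xi$ implies $K(e)\subseteq K_\xi$. Also, every basis element $e$ lies in some $\Sigma_\xi$ with $K(e)=K_\xi$.

Let $U(D)$ be spanned by those $e$ with $D\subseteq D(e)\setminus K(e)$. Put $X(D)=\{\xi:K_\xi\cap D=\varnothing\}$, and let $C_\xi(D)$ be the subcomplex of $C(D)$ spanned by its basis elements in $\Sigma_\xi$. The preceding observations give
$$U(D)=\sum_{\xi\in X(D)}C_\xi(D).\tag{3.2}$$
So $U$ is a subcomplex. We have
$$Q^\sharp=\bigoplus_e\mathcal B1_{D(e)\cap K(e)}e,$$
and $c(e)$ is supported on $K(e)$. This proves (1) and (2).

For (3), form the Čech double complex of the covering (3.2). Its $q$th column is
$$\bigoplus_{(\xi_0,\dots,\xi_q)\in X(D)^{q+1}}C_{\xi_0}(D)\cap\dots\cap C_{\xi_q}(D).$$
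In the Čech direction it splits according to the basis elements $e$. The summand belonging to $e$ is the ordered chain complex of the full simplex on $\{\xi\in X(D):e\in\Sigma_\xi\}$. So the total complex has the homology of $U(D)$.

A nonempty intersection $\Sigma_{\xi_0}\cap\dots\cap\Sigma_{\xi_q}$ has the form $gL\times J$, where $(L,J)$ is closed, $W\le L$, and $gLg^{-1}$ fixes each $\xi_a$. By Lemma 3.1 the columns are exact in positive degrees. Hence $H_*(U)$ is the homology of the complex of $G$-presheaves
$$\check C_q(D)=\bigoplus_{(\xi_0,\dots,\xi_q)\in X(D)^{q+1}}H_0\big(C_{\xi_0}(D)\cap\dots\cap C_{\xi_q}(D)\big).$$

We claim that $\check C_q$ is $W$-thin. It suffices to consider an element $u$ of a single summand. After translating, we may assume that this summand is $N_{L,J}(D)$, that $L$ fixes its index, and that $W\le L$. Take $Y\subseteq L$ and $\nu$ showing that $u$ is $W$-thin in $N_{L,J}$.

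If $F\le G$ is a finite subgroup containing $Y$, split it into left cosets of $F\cap L$. Each coset contributes at most $\nu[F\cap L:F\cap W]$ generators to the group in (2.2). The total is at most $\nu[F:F\cap W]$, proving the claim.

Thus every $H_q(U)$ is $W$-thin. Finally, $H_0(Q)$ is a quotient of $N$, and $H_q(Q)$ embeds in $H_{q-1}(U)$ for $q\ge1$. ∎

## 4. The vanishing theorem

For integers $-1\le l\le j$, say that a pair $(G,E)$, with $E\le G\le\Gamma$, *satisfies $V(l,j)$* if
$$\operatorname{Ext}^i_{\Lambda_G}(N^\sharp,M)=0\qquad(0\le i<j-l)$$
for every $E$-thin $G$-presheaf $N$ and every $\Lambda_G$-module $M$ of type $l$. The condition $V(l,l)$ is vacuous.

We use the derived category with homological grading. Thus $M[i]$ is concentrated in degree $i$, and $\tau_{\ge a}$ retains the homology in degrees at least $a$.

**Lemma 4.1.** *Suppose that $(G,E)$ satisfies $V(l,j)$. Let $N$ be $E$-thin, and let $X$ be a nonnegatively graded complex of $\Lambda_G$-modules of type $l$. For $0\le a\le j-l$, every morphism $N^\sharp\to X$ in the derived category factors through $\tau_{\ge a}X$.*

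*Proof.* The complex $\tau_{<a}X$ is an iterated extension of the objects $H_q(X)[q]$ with $0\le q<a$. For each of these, $\operatorname{Ext}^q_{\Lambda_G}(N^\sharp,H_q(X))=0$. So the composite $N^\sharp\to X\to\tau_{<a}X$ is zero. ∎

**Lemma 4.2 (ranges add).** *Let $-1\le l\le k\le j$ with $k\ge0$. Let $W\le E\le G$ with $|W|\le\aleph_k$. If $(G,W)$ satisfies $V(l,k)$ and $(G,E)$ satisfies $V(k,j)$, then $(G,E)$ satisfies $V(l,j)$.*

*Proof.* Let $N$ be $E$-thin, let $M$ have type $l$, and let $i<j-l$. By Lemma 3.2, any morphism $N^\sharp\to M[i]$ factors through a complex $Q^\sharp$ of modules of type $k$, where the presheaves $H_q(Q)$ are $W$-thin. By Lemma 4.1, it factors through $\tau_{\ge j-k}Q^\sharp$.

There are no nonzero morphisms from this truncation to $M[i]$. Homology in degrees above $i$ contributes nothing. For $j-k\le q\le i$ we have $i-q<k-l$, and so $\operatorname{Ext}^{i-q}_{\Lambda_G}(H_q(Q)^\sharp,M)=0$ by $V(l,k)$. ∎

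**Lemma 4.3 (gluing).** *Let $(X_\alpha)$ be a well-ordered inverse system of cochain complexes, with surjective transition maps and with $X_\alpha=\varprojlim_{\beta<\alpha}X_\beta$ at limit stages. If $H^{i-1}(X_\alpha)=0$ for all $\alpha$, then*
$$H^i(\varprojlim X_\alpha)\to\prod_\alpha H^i(X_\alpha)$$
*is injective.*

*Proof.* Let $(c_\alpha)$ be a compatible family of coboundaries of degree $i$. We construct compatible $b_\alpha$ with $\delta b_\alpha=c_\alpha$, taking limits at limit stages. Given $b_\alpha$, choose $b$ with $\delta b=c_{\alpha+1}$. The cocycle $b|_\alpha-b_\alpha$ equals $\delta h$ for some $h$. Lift $h$ to $\tilde h\in X_{\alpha+1}$, and set $b_{\alpha+1}=b-\delta\tilde h$. ∎

For $0\le l<j$, call $(G,E)$ *$(l,j)$-good* if $|E|\le\aleph_j$ and every subgroup $H\le G$ with $|H|<\aleph_j$ is outweighed in $G$ by some $W\le E$ with $|W|\le\aleph_l$.

**Proposition 4.4.** *Every $(l,j)$-good pair satisfies $V(l,j)$.*

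*Proof.* We use induction on $j$, for all $l$ and all pairs simultaneously. Let $(G,E)$ be $(l,j)$-good. Let $C$ be a free resolution of an $E$-thin presheaf $N$, with basis $G\times I$, and let $M$ have type $l$.

For fixed $j$, we use induction on $\lambda=|G|+|I|$. No subgroup outweighs $G$ in $G$, so $\lambda\ge\aleph_j$.

Suppose that $\lambda>\aleph_j$. Write $(G,I)$ as the union of a continuous chain of closed pairs $(G_\alpha,I_\alpha)$ of smaller cardinality, all containing $E$. Each $(G_\alpha,E)$ is $(l,j)$-good. The complexes
$$X_\alpha=\operatorname{Hom}_{\Lambda_{G_\alpha}}(C_{G_\alpha,I_\alpha}^\sharp,M)$$
form a continuous inverse system with surjective transition maps and limit $\operatorname{Hom}_{\Lambda_G}(C^\sharp,M)$. By induction their cohomology vanishes below degree $j-l$. Lemma 4.3 gives the result.

Now suppose that $\lambda=\aleph_j$. Write $(G,I)$ as the union of a continuous chain of closed pairs $(G_\alpha,I_\alpha)$, $\alpha<\omega_j$, of cardinality at most $\aleph_{j-1}$. By goodness we can arrange that $G_\alpha$ is outweighed in $G$ by a subgroup
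$$W_\alpha\le E\cap G_{\alpha+1},\qquad |W_\alpha|\le\aleph_l.$$
Write $E_\alpha=E\cap G_\alpha$, $C_\alpha=C_{G_\alpha,I_\alpha}$ and $N_\alpha=N_{G_\alpha,I_\alpha}$. Let $\Delta$ be the closed unbounded set of ordinals $\omega_{j-1}\cdot\eta$ with $0<\eta<\omega_j$.

**Step 1: for $\alpha\in\Delta$, the pair $(G_\alpha,E_\alpha)$ satisfies $V(l,j-1)$.**

We may assume that $l<j-1$. Let $\operatorname{cf}\alpha=\omega_a$, so that $a\le j-1$.

(a) *If $a>l$, there is $E'\le E_\alpha$ such that $(G_\alpha,E')$ is $(l,a)$-good.*

Let $E'$ be generated by the $W_\beta$, for $\beta$ in a cofinal subset of $\alpha$ of size $\aleph_a$. Any subgroup of $G_\alpha$ of size less than $\aleph_a$ lies in $G_\beta$ for one of these $\beta$, and is outweighed by $W_\beta$.

(b) *If $a<j-1$, then $(G_\alpha,E_\alpha)$ is $(\max(a,l),j-1)$-good.*

Here $\alpha=\omega_{j-1}\cdot\eta$ with $\eta$ a limit ordinal. So $\alpha$ has a cofinal subset $\Theta$ of size $\aleph_a$ whose members have cofinality $\omega_{j-1}$. Let $H\le G_\alpha$ have size less than $\aleph_{j-1}$. For each $\beta\in\Theta$, choose $\beta'<\beta$ with $H\cap G_\beta\le G_{\beta'}$. Put
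$$W=\langle W_{\beta'}:\beta\in\Theta\rangle.$$
Then $W\le E_\alpha$ and $|W|\le\aleph_{\max(a,l)}$.

Given a finite $Y\subseteq G_\alpha$ and a constant $\nu$, choose $\beta\in\Theta$ with $Y\subseteq G_\beta$. There is a finite subgroup $F\le G_\beta$ containing $Y$ such that
$$|F\cap W|\ge|F\cap W_{\beta'}|>\nu|F\cap G_{\beta'}|\ge\nu|F\cap H|.$$
So $W$ outweighs $H$ in $G_\alpha$, proving (b).

Now apply the induction hypothesis on $j$. If $a\le l$, Step 1 follows from (b). If $a=j-1$, it follows from (a), since $E_\alpha$-thin presheaves are $E'$-thin. If $l<a<j-1$, it follows from (a), (b) and Lemma 4.2.

**Step 2: a cocycle $c$ of degree $i<j-l$ restricts to a coboundary on $C_\alpha^\sharp$, for each $\alpha\in\Delta$.**

Choose a set $S\subseteq\Gamma$ of size at most $\aleph_{j-1}$ supporting all values of $c$ on $C_\alpha^\sharp$. By goodness, some $W\le E$ of size at most $\aleph_l$ outweighs $\langle G\cap SS^{-1}\rangle$ in $G$.

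Apply Lemma 3.2 to $c$ and $W$, with $k=l$, obtaining $U$ and $Q$. Put $Q_\alpha=C_\alpha/(C_\alpha\cap U)$. Then
$$Q_\alpha^\sharp=\bigoplus_{e\in G_\alpha\times I_\alpha}\mathcal B1_{D(e)\cap K(e)}e$$
is a complex of $\Lambda_{G_\alpha}$-modules of type $l$. The restriction of $c$ represents the composite
$$N_\alpha^\sharp\longrightarrow Q_\alpha^\sharp\longrightarrow M[i].$$

Since $i\le j-1-l$, Step 1 and Lemma 4.1 show that the first arrow factors through $\tau_{\ge i}Q_\alpha^\sharp$. A morphism from this truncation to $M[i]$ is determined by its effect on $H_i$. It therefore suffices to show that the composite
$$H_i(Q_\alpha)^\sharp\longrightarrow H_i(Q)^\sharp\xrightarrow{\ \varphi\ }M$$
is zero, where $\varphi$ is the $\Lambda_G$-linear map induced by $c$.

If $u\in H_i(Q)(D)$ comes from $H_i(Q_\alpha)(D)$, then $\varphi[u]$ is supported on $S$. Since $H_i(Q)$ is a $W$-thin $G$-presheaf, Lemma 2.1 gives $\varphi[u]=0$. This proves Step 2.

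By Step 1, the complexes $\operatorname{Hom}_{\Lambda_{G_\alpha}}(C_\alpha^\sharp,M)$, $\alpha\in\Delta$, have no cohomology in degree $i-1$. Step 2 and Lemma 4.3 now show that $c$ is a coboundary. ∎

It remains to find good pairs.

**Lemma 4.5.** *Suppose that $|\Gamma|=\aleph_n$ and $0\le l<n$. There are $j$ with $l<j\le n$ and $E\le\Gamma$ such that $(\Gamma,E)$ is $(l,j)$-good.*

*Proof.* Call a set *small* if it has cardinality at most $\aleph_l$. For $l\le m<\omega$, a set of size at most $\aleph_m$ has a family of at most $\aleph_m$ small subsets that is cofinal under inclusion. This follows by induction on $m$, since small subsets of $\omega_m$ are bounded when $m>l$. The same statement follows for the small subgroups of a group.

Since $\Gamma$ is locally finite, there is an ultrafilter on its set of finite subgroups containing $\{F:Y\subseteq F\}$ for every finite $Y\subseteq\Gamma$. “Almost all” refers to this ultrafilter. For small subgroups, define
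$$L\preceq L'\iff |F\cap L|\le|F\cap L'|\text{ for almost all }F.$$
This is a total preorder extending inclusion.

Every small subgroup $L$ has infinite index in some small subgroup $L^+$. For each constant $\nu$ we then have
$$|F\cap L^+|>\nu|F\cap L|\quad\text{for almost all }F.\tag{4.1}$$
So the preorder has no greatest element. Any $\aleph_l$ of its elements have an upper bound, and it has a cofinal subset of size at most $\aleph_n$. Its cofinality is therefore $\aleph_j$ for some $j$ with $l<j\le n$. Let $E$ be generated by a cofinal family $\mathcal W$ of size $\aleph_j$.

Let $H\le\Gamma$ have size less than $\aleph_j$. Its small subgroups have a family of size at most $\aleph_{j-1}$ that is cofinal under inclusion. Hence they have a common $\preceq$-upper bound $L$. Choose $W\in\mathcal W$ with $L^+\preceq W$.

Given a finite $Y\subseteq\Gamma$ and a constant $\nu$, put $K=\langle W,Y\rangle$. Then $K\cap H$ is a small subgroup of $H$, so $K\cap H\preceq L$. By (4.1), almost all $F$ contain $Y$ and satisfy
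$$|F\cap W|>\nu|F\cap K\cap H|.$$
The finite subgroup $F\cap K$ shows that $W$ outweighs $H$ in $\Gamma$. ∎

**Proof of Theorem A(1).** First let $|\Gamma|=\aleph_n$. We show by downward induction on $l$ that $(\Gamma,\Gamma)$ satisfies $V(l,n)$ for $n\ge l\ge0$. This is vacuous for $l=n$. For $l<n$, take $j$ and $E$ from Lemma 4.5. Then $(\Gamma,E)$ satisfies $V(l,j)$ by Proposition 4.4, and $(\Gamma,\Gamma)$ satisfies $V(j,n)$ by induction. Lemma 4.2 gives $V(l,n)$.

Let $W\le\Gamma$ be countably infinite. It outweighs every finite subgroup, so $(\Gamma,W)$ satisfies $V(-1,0)$ by Lemma 2.1. One more application of Lemma 4.2 shows that $(\Gamma,\Gamma)$ satisfies $V(-1,n)$. Taking $N=\mathbb Z$ and using (2.1), we obtain
$$H^i(\Gamma,A\Gamma)=0\qquad(0\le i\le n).$$

For $|\Gamma|>\aleph_n$, use induction on $|\Gamma|$. Write $\Gamma$ as the union of a continuous chain of subgroups of smaller cardinality, each of size at least $\aleph_n$. The restriction of $A\Gamma$ to each of them is an induced module. Apply Lemma 4.3 to their standard cochain complexes. ∎

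## 5. The top degree

Let $K$ be locally finite with $|K|\le\aleph_m$, and let $X$ be a $\mathbb ZK$-module. For every abelian group $A$,
$$\operatorname{Ext}^i_{\mathbb ZK}(X,AK)=0\quad
\begin{cases}\text{for }i>m+1,&\text{if $X$ is free abelian},\\ \text{for }i>m+2,&\text{in general}.\end{cases}\tag{5.1}$$
In the first case the Ext group is $H^i(K,\operatorname{Hom}_{\mathbb Z}(X,AK))$. The coefficient module is coinduced over every finite subgroup, so (UB) applies. The second case follows by writing $X$ as a quotient of a free module.

Call a submodule *pure* if the quotient is torsion-free as an abelian group. For $a\in A$, let $a_*:\mathbb ZK\to AK$ be the map $x\mapsto x\otimes a$.

**Proposition 5.1.** *Let $H\le K$ be locally finite groups, both of cardinality $\aleph_n$. Let $N$ be a nonzero pure $\mathbb ZK$-submodule of $\mathbb Z[K/H]$. There is an injective homomorphism*
$$A^{\aleph_n}\longrightarrow\operatorname{Ext}^{n+1}_{\mathbb ZK}(N,AK),$$
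*natural in the abelian group $A$.*

Taking $H=K=G$ and $N=\mathbb Z$ gives the embedding in Theorem A(2). There are at most $|A|^{\aleph_n}$ cochains, so the cardinality formula follows.

*Proof.* We use induction on $n$.

**The case $n=0$.** By purity there are $u\in N$ and an additive map $\lambda:\mathbb Z[K/H]\to\mathbb Z$ with $\lambda(u)=1$. Write $K$ as an increasing union of finite subgroups $K_i$, and put $H_i=H\cap K_i$ and $N_i=N\cap\mathbb Z[K_i/H_i]$. We can arrange that
$$u\in N_0,\qquad |H_{i+1}|>4|K_i|^2.$$

Since $N=\varinjlim\mathbb ZK\otimes_{\mathbb ZK_i}N_i$, the usual telescope exact sequence embeds in $\operatorname{Ext}^1_{\mathbb ZK}(N,AK)$ the cokernel of the endomorphism
$$(b_i)\longmapsto(b_i-b_{i+1}|_{N_i})$$
of $\prod_i\operatorname{Hom}_{\mathbb ZK_i}(N_i,AK)$.

Choose $x_i\in K_{i+1}\setminus K_i$. For $(a_i)\in A^\omega$, define $K_i$-linear maps $f_i:N_i\to AK$ by
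$$f_i(y)=\sum_{g\in K_i}\lambda(g^{-1}y)\,gx_i\otimes a_i .$$
Suppose that $f_i=b_i-b_{i+1}|_{N_i}$ for every $i$. For all large $i$, the element
$$w=b_{i+1}(u)=b_0(u)-f_0(u)-\dots-f_i(u)$$
is supported on $K_i\cup K_ix_i$, and has coefficient $-a_i$ at $x_i$.

Suppose that $a_i\ne0$ for such an $i$. A maximal family of $K_{i+1}$-translates of $w$ with pairwise disjoint supports has at least $|K_{i+1}|/(4|K_i|^2)$ members. They generate a direct sum of copies of the nonzero cyclic group $\mathbb Zw$. But they lie in $b_{i+1}(N_{i+1})$, which has a generating set of size at most $[K_{i+1}:H_{i+1}]$. This contradicts the choice of $K_{i+1}$.

Thus the class of $(f_i)$ vanishes only if $a_i=0$ for all large $i$. Partition $\omega$ into infinitely many infinite sets, and restrict to sequences constant on each part. This gives the required natural injection.

**The case $n\ge1$.** Let $P$ be a free resolution of $N$ with at most $\aleph_n$ basis elements. By closing under boundaries and witnesses to exactness, choose continuous chains $(K_\alpha)$ and $(P_\alpha)$, $\alpha<\omega_n$, with unions $K$ and $P$, such that:

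- $K_\alpha$ and $H_\alpha=H\cap K_\alpha$ have cardinality $\aleph_{n-1}$, and $[H_{\alpha+1}:H_\alpha]$ is infinite;
- $P_\alpha$ is the $\mathbb ZK_\alpha$-span of at most $\aleph_{n-1}$ basis elements, and resolves $N_\alpha=N\cap\mathbb Z[K_\alpha/H_\alpha]\ne0$.

Put $T_\alpha=P_{\alpha+1}/\mathbb ZK_{\alpha+1}P_\alpha$. This is a complex of free $\mathbb ZK_{\alpha+1}$-modules, with homology only in degrees $0$ and $1$. Its first homology is
$$N'_\alpha=\ker\big(\mathbb ZK_{\alpha+1}\otimes_{\mathbb ZK_\alpha}N_\alpha\to N_{\alpha+1}\big).$$
The induced module here is pure in $\mathbb Z[K_{\alpha+1}/H_\alpha]$, and $N_{\alpha+1}$ is torsion-free. So $N'_\alpha$ is also pure in $\mathbb Z[K_{\alpha+1}/H_\alpha]$.

We claim that $N'_\alpha\ne0$. Take a nonzero $u\in N_\alpha$, with support of size $r$. Choose a finite $F\le K_{\alpha+1}$ containing representatives of the cosets in this support, with $[F\cap H_{\alpha+1}:F\cap H_\alpha]>r$. Choose a basis of $\mathbb QFu\subseteq\mathbb Q[K_{\alpha+1}/H_\alpha]$ among the translates of $u$. The supports of its members cover $F/(F\cap H_\alpha)$, so
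$$\operatorname{rank}\mathbb ZFu\ge[F:F\cap H_\alpha]/r>[F:F\cap H_{\alpha+1}].$$
The image of $\mathbb ZFu$ in $N_{\alpha+1}$ has rank at most the last number. This proves the claim.

For each $\mathbb ZK_{\alpha+1}$-module $M$ there is a natural exact sequence
$$\operatorname{Ext}^q(H_0T_\alpha,M)\to H^q\operatorname{Hom}(T_\alpha,M)\to\operatorname{Ext}^{q-1}(N'_\alpha,M)\to\operatorname{Ext}^{q+1}(H_0T_\alpha,M).$$
If $M$ is an induced module, (5.1) with $m=n-1$ therefore gives
$$H^{n+1}\operatorname{Hom}(T_\alpha,M)\twoheadrightarrow\operatorname{Ext}^n(N'_\alpha,M),\qquad H^{n+2}\operatorname{Hom}(T_\alpha,M)=0.\tag{5.2}$$

Apply the induction hypothesis to $N'_\alpha$. By naturality, the image of the constant sequence $1$ is a class in $\operatorname{Ext}^n(N'_\alpha,\mathbb ZK_{\alpha+1})$ whose image under $a_*$ is nonzero whenever $a\ne0$. By (5.2), it lifts to an $(n+1)$-cocycle $c_\alpha$ on $T_\alpha$, with values in $\mathbb ZK_{\alpha+1}$. Thus
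$$a_*c_\alpha\text{ is not a coboundary on }T_\alpha\text{ whenever }0\ne a\in A.\tag{5.3}$$

We now construct an $(n+1)$-cocycle $c$ on $P$, with values in the free module $\bigoplus_{\beta<\omega_n}\mathbb ZKt_\beta$, such that:

- $c(P_\alpha)\subseteq\bigoplus_{\beta<\alpha}\mathbb ZK_\alpha t_\beta$;
- the $t_\alpha$-component of $c|_{P_{\alpha+1}}$ is $c_\alpha$.

Start with zero on $P_0$, and take unions at limit stages. Given $c|_{P_\alpha}$, extend it linearly to $\mathbb ZK_{\alpha+1}P_\alpha$. By the vanishing in (5.2), it extends to a cocycle on $P_{\alpha+1}$ with values in $\bigoplus_{\beta<\alpha}\mathbb ZK_{\alpha+1}t_\beta$. Add $c_\alpha t_\alpha$ to this extension.

Choose $x_\alpha\in K_{\alpha+2}\setminus K_{\alpha+1}$. For $\mathbf a=(a_\alpha)\in A^{\omega_n}$, let $c_{\mathbf a}$ be the composite of $c$ with the $K$-linear map $t_\alpha\mapsto x_\alpha\otimes a_\alpha$. This is an $AK$-valued cocycle, additive in $\mathbf a$ and natural in $A$.

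Let $\pi_\alpha:AK\to AK_{\alpha+1}$ be projection onto the coset $K_{\alpha+1}x_\alpha$, followed by right multiplication by $x_\alpha^{-1}$. It is $K_{\alpha+1}$-linear and kills $AK_{\alpha+1}$. Since $x_\beta\in K_{\alpha+1}$ for $\beta<\alpha$,
$$\pi_\alpha c_{\mathbf a}|_{P_{\alpha+1}}=(a_\alpha)_*c_\alpha .$$

Suppose that $c_{\mathbf a}=\delta b$. Elements of $AK$ have finite support, so $b(P_\alpha)\subseteq AK_\alpha$ for all $\alpha$ in a closed unbounded subset of $\omega_n$. For these $\alpha$, the cochain $\pi_\alpha b|_{P_{\alpha+1}}$ factors through $T_\alpha$, and (5.3) forces $a_\alpha=0$.

Finally, partition $\omega_n$ into $\aleph_n$ stationary sets, as is possible by Ulam's theorem. On the sequences constant on each part, the map $\mathbf a\mapsto[c_{\mathbf a}]$ is injective. ∎

This completes the proof of Theorem A.

## 6. Amenable groups and Kropholler's hierarchy

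This section is independent of Sections 2–5.

**Lemma 6.1.** *Let $K$ be amenable, $k$ a field, and $f:k[Y]\to k[X]$ a homomorphism of permutation $kK$-modules. Suppose that the orbit $K_xy$ is infinite whenever $x\in\operatorname{supp}f(y)$. Then $f$ is not injective on any nonzero submodule $N$.*

*Proof.* Suppose that $f|_N$ is injective. Let $\Omega$ be the set of partial injections $\mu$ from $Y$ to $X$ such that $\mu(y)\in\operatorname{supp}f(y)$ whenever $\mu(y)$ is defined, and such that the domain of $\mu$ meets the support of every nonzero element of $N$. This is a closed $K$-invariant subset of the compact space $\prod_y(\operatorname{supp}f(y)\sqcup\{*\})$.

Let $N_0\subseteq N$ be a finite-dimensional subspace. By the Cauchy–Binet formula there are sets $Y_0\subseteq Y$ and $X_0\subseteq X$, of size $\dim N_0$, such that $N_0$ projects isomorphically onto $k[Y_0]$ and the $Y_0\times X_0$ minor of $f$ is nonzero. A nonzero term of this determinant gives a partial injection satisfying the conditions for $N_0$. By compactness, $\Omega\ne\varnothing$.

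Amenability gives an invariant probability measure on $\Omega$. For $x\in\operatorname{supp}f(y)$, the event $\mu(y)=x$ has infinitely many pairwise disjoint translates under $K_x$, so it has measure zero. Hence the domain of $\mu$ almost surely misses any given finite subset of $Y$. This is impossible for the support of a nonzero element of $N$. ∎

**Proof of Theorem C(1).** Let $S$ be a simple quotient ring of $R$, and $k$ its prime field. A projective $RG$-resolution of $R$ gives a projective $SG$-resolution of $S$, and $k$ is a $kG$-summand of $S$. So $\operatorname{cd}_kG\le\operatorname{cd}_RG$. It suffices to prove the following statement and apply it with $K=H=G$ and $N=k$.

*Let $K$ be amenable, let $H\le K$ have cardinality at least $\aleph_n$, and let $N\subseteq k[K/H]$ be a nonzero submodule. Let $P$ and $B$ be free resolutions of $N$ and $k[K/H]$. No chain map $\phi:P\to B$ lifting the inclusion vanishes in all degrees above $n$.*

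Suppose that such a $\phi$ exists. If $n=0$, then $\phi_0$ factors through $N$. So $B_0\to k[K/H]$ is injective on a nonzero submodule, contrary to Lemma 6.1.

Let $n\ge1$. By closing off as in Section 5, choose $L\le K$ with $L$ and $H'=L\cap H$ of cardinality $\aleph_{n-1}$, and $kL$-subcomplexes $P'\subseteq P$ and $B'\subseteq B$ spanned by basis elements. We can arrange that they resolve $N\cap k[L/H']\ne0$ and $k[L/H']$ respectively, and that $\phi(P')\subseteq B'$.

Let $\bar P$ and $\bar B$ be their $kK$-spans. Then $\bar B$ resolves $k[K/H']$, and $\bar P$ resolves a nonzero submodule $\bar N$ of it. Since $[H:H']$ is infinite, Lemma 6.1 gives
$$N''=H_1(P/\bar P)=\ker(\bar N\to k[K/H])\ne0 .$$

The complex $P/\bar P$ has no homology above degree $1$. So a free resolution $P''$ of $N''$ admits a chain map to $(P/\bar P)[-1]$ inducing the identity on $H_0$. Compose it with
$$(P/\bar P)[-1]\xrightarrow{\ \phi\ }(B/\bar B)[-1]\longrightarrow\bar B,$$
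where the last arrow is the connecting chain map of the degreewise split sequence $0\to\bar B\to B\to B/\bar B\to0$. The composite lifts the inclusion $N''\subseteq k[K/H']$ and vanishes above degree $n-1$. This contradicts the induction hypothesis. ∎

**Lemma 6.2.** *Let $d\ge-1$. Let an abelian group $G$ be the union of an increasing chain of proper subgroups $G_\alpha$, $\alpha<\delta$, with $\operatorname{cf}\delta\ge\omega_{d+1}$. Let $C$ be an augmented complex of permutation $\mathbb ZG$-modules in which the stabiliser of each basis element lies in some $G_\alpha$. No augmentation-preserving $G$-chain map $f$ from the bar resolution $P(G)$ to $C$ vanishes in all degrees above $d$.*

*Proof.* This is clear for $d=-1$. Let $d\ge0$, and suppose that $f$ exists.

Construct increasing sequences, indexed by $\xi<\omega_d$, of subgroups $L_\xi$, sets $\Sigma_\xi$ of basis elements, and ordinals $\alpha_\xi<\delta$, as follows. Both $L_\xi$ and $\Sigma_\xi$ have size at most $\aleph_d$. The set $\Sigma_\xi$ spans an $L_\xi$-subcomplex containing $f(P(L_\xi))$. The subgroup $G_{\alpha_\xi}$ contains $L_\xi$ and the stabilisers of the members of $\Sigma_\xi$, but does not contain $L_{\xi+1}$.

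Put $L=\bigcup L_\xi$ and $\Sigma=\bigcup\Sigma_\xi$, and let $C'$ be the span of $\Sigma$. Then $L$, its chain of subgroups $L\cap G_{\alpha_\xi}$, and $C'$ satisfy the hypotheses for $d-1$.

The elements $g\in G$ with $g\Sigma\cap\Sigma\ne\varnothing$ lie in at most $\aleph_d$ cosets of stabilisers, and hence in a single $G_\alpha$. Choose $g$ outside this subgroup. Since $G$ is abelian, there is an $L$-linear homotopy $s:P(L)\to P(G)$ with $\partial s+s\partial=g-1$.

Let $\pi:C\to C'$ be the coordinate projection, and put $\theta=\partial\pi-\pi\partial$. Then $\partial\theta=-\theta\partial$, and $\theta$ vanishes on both $C'$ and $gC'$. It follows that $f'=\theta fs$ is an $L$-chain map $P(L)\to C'$. It vanishes above degree $d-1$. In degree $0$, writing $\varepsilon$ for the augmentation,
$$\varepsilon f'=-\varepsilon\pi f(g-1)=\varepsilon f.$$
This contradicts the induction hypothesis. ∎

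**Proof of Theorem C(2).** Recall that $\mathbf H\mathfrak F$ is the smallest class that contains the finite groups and contains every group with a finite-dimensional contractible $G$-CW-complex whose stabilisers are in the class.

An abelian group of cardinality $\aleph_{\omega+1}$ is the union of a chain of proper subgroups of length $\omega_{\omega+1}$. Every subgroup of smaller cardinality lies in a term of this chain. By Lemma 6.2, every action of the group on a finite-dimensional contractible complex has a stabiliser of cardinality $\aleph_{\omega+1}$.

So the class of groups with no abelian subgroup of that cardinality has both closure properties above, and contains $\mathbf H\mathfrak F$. Conversely, every abelian group of cardinality at most $\aleph_\omega$ lies in $\mathbf H\mathfrak F$ by [2, Theorem 7.2]. ∎
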